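\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mD}{\mathbf{D}}
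\newcommand{\mE}{\mathbf{E}}
\newcommand{\mF}{\mathbf{F}}
\newcommand{\mG}{\mathbf{G}}
\newcommand{\mH}{\mathbf{H}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mJ}{\mathbf{J}}
\newcommand{\mL}{\mathbf{L}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\mX}{\mathbf{X}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Tcal}{\mathcal{T}}

\title{Nearly-Tight Randomized, Parallel and Quantum Oracle Complexity of\\ Packing and Covering Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the randomized and quantum matrix-vector complexity of packing and covering linear programs, and show that parallel queries do not reduce it. Estimating the optimum of an $n\times n$ instance within a factor $1+\eps$ takes $\Omega(1/\eps)$ adaptive rounds, even for a quantum algorithm that makes $n^{1-\delta}$ exact queries in superposition per round. A recent deterministic algorithm matches this bound with one query per round. The previous bound of this order held only for deterministic algorithms that make one query at a time. We also prove a nearly tight quantum lower bound of $\widetilde\Omega(\eps^{-2/3})$ queries for zero-sum games with additive error $\eps$.
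\end{abstract}

\section{Introduction}

Packing and covering linear programs (LPs) are the linear programs with nonnegative data. Luby and Nisan \cite{LN93} showed that they can be $(1+\eps)$-approximated in $\mathrm{poly}(\log n,1/\eps)$ parallel iterations, whatever the magnitudes of the coefficients. Later work reduced the dependence on accuracy to $1/\eps^2$ \cite{You01,AO15,MRWZ16}. Diakonikolas and Kornowski \cite{DK26} recently reached $1/\eps$, with a deterministic algorithm that makes $O(\log(n)\log(n/\eps)/\eps)$ matrix-vector products. They also proved that deterministic algorithms need $\Omega(\log(1/\eps)/\eps)$ products.

Their hard instances are easy once random queries are allowed. The unknown part of each instance consists of a rank-one term and blocks of rank $O(\log(1/\eps))$ on two block diagonals. A single nonadaptive batch of $O(\log(1/\eps))$ random products therefore recovers the whole matrix. To our knowledge, the best randomized lower bound was $\widetilde\Omega(\eps^{-2/3})$, inherited from zero-sum games \cite{WF26}. This leaves three ways in which one might beat $1/\eps$: (1) by randomization, (2) by computing many products at once, as a parallel machine can, and (3) by querying in quantum superposition. We rule out all three, including their combination.

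\subsection{Problem Setup and Main Results}

As in \cite{DK26}, we work with the game of a nonnegative matrix $\mA\in\R_+^{n\times n}$, whose value is
\[
\val(\mA):=\min_{\bx\in\Delta_n}\max_{\by\in\Delta_n}\bx^\top\mA\by .
\]
Here $\Delta_n$ is the probability simplex. A \emph{$(1+\eps)$-estimate} is a number between $\val(\mA)/(1+\eps)$ and $(1+\eps)\val(\mA)$. An algorithm proceeds in rounds, and in each round it obtains $q$ exact products $\mA\bv$ or $\mA^\top\bv$. The query vectors are arbitrary real vectors, and computation between rounds is free. The formal versions of the following statement are Theorems~\ref{thm:main} and~\ref{thm:additive}.

\begin{theorem}[Main theorem; informal]
Suppose $n\ge Cq(\eps^{-1}\log n)^{13}$. A randomized or quantum algorithm that makes $q$ queries per round and outputs a $(1+\eps)$-estimate with probability $2/3$ needs
\[
\Omega\Big(\frac1\eps\cdot\frac{\log n}{\log(q\eps^{-1}\log n)}\Big)\ \ge\ \Omega\Big(\frac1\eps\Big)
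\]
rounds. For randomized algorithms, this holds even if each round also returns $q^2$ arbitrary linear measurements of $\mA$.

For games with entries in $[-1,1]$, estimating the value to additive error $\eps$ takes $\Omega(\eps^{-2/3}/\log^{1/3}(1/\eps))$ randomized or quantum queries in total.
\end{theorem}

Three cases of the first bound are worth stating.
\begin{itemize}
\item Take $q=1$. Together with the algorithm of \cite{DK26}, the theorem shows that the deterministic, randomized and quantum complexities are all $\widetilde\Theta(1/\eps)$, already for $n=\mathrm{poly}(1/\eps)$.
\item Take $q=n^{1-\delta}$ for fixed $\delta>0$, with $\eps\ge n^{-\delta/14}$ and $n$ large. Then $\Omega(1/\eps)$ rounds are still needed, although $n$ products would reveal the entire matrix. The parallel depth of \cite{DK26} is thus nearly optimal in this model.
\item Take $q=1$ and fix $\eps$. Then $\Omega(\log n/\log\log n)$ queries are needed, so no algorithm has dimension-free complexity.
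\end{itemize}
The second bound matches the deterministic $\widetilde O(\eps^{-2/3})$ algorithm of \cite{KOS26}.

These are oracle lower bounds, and they do not bound the running time of an algorithm that reads $\mA$ entry by entry. Logarithmic gaps also remain. In particular, for $n=\mathrm{poly}(1/\eps)$ we do not recover the extra factor $\log(1/\eps)$ that \cite{DK26} obtain for deterministic algorithms.

\subsection{Estimating the Value Is No Harder Than Solving}

The packing LP $\max\{\bone^\top\bx:\mA^\top\bx\le\bone,\ \bx\ge0\}$ and the covering LP $\min\{\bone^\top\by:\mA\by\ge\bone,\ \by\ge0\}$ both have optimum $1/\val(\mA)$. A feasible $(1+\eps)$-approximate solution to either one gives a $(1+\eps)$-estimate with no further query. A near-optimal strategy for either player gives an estimate after one more product. Our bounds therefore apply to each of these tasks separately. They also apply to mixed packing-covering feasibility, since our hard instances only require comparing the optimum with a fixed threshold.

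\subsection{Technical Overview}

\paragraph{A path that determines the value.}
We start from $K\approx1/\eps$ diagonal blocks of ones and add a path of rank-one \emph{links} with alternating signs. The path visits sets of rows and sets of columns in turn. If its length is odd, the links cancel on a strategy of the row player. If its length is even, they cancel on a strategy of the column player. The two values differ by a factor $1+\Theta(1/K)$, so estimating the value detects the last link. Taking nested sets lets many links share a block without making any entry negative. The telescoping path with nested supports comes from \cite{DK26}, which builds on \cite{KS26}. There the vectors are chosen in response to the queries. We draw them in advance, at random.

\paragraph{Hiding the path.}
Each link is a single unit entry planted in an $N\times N$ matrix of weak Gaussian noise, which we call a \emph{tile}. The row of each planted entry is the column of the previous one. The noise barely changes the value of the game. Yet a linear measurement cannot see a planted entry whose row and column are both unknown. A classical algorithm therefore uncovers at most one link per round, by a short relative entropy computation.

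\paragraph{Quantum queries.}
The usual quantum argument compares two oracles that agree on most queries. That approach fails here. A query multiplies the state by $e^{i\inner{\mA,\mM}}$ for a low-rank matrix $\mM$ of unbounded norm, so changing one entry of $\mA$ can change almost every phase.

We instead hold the noisy tile in a quantum register and pass to its Fourier variable $\mP$. Planting an entry at $(a,b)$ multiplies the initial state by $e^{-iP_{ab}}$, and a query translates $\mP$ by $\mM$. If these two operations commuted, planting could be postponed until the algorithm had finished. They do not commute, and the error $M_{ab}$ is unbounded.

The main new step is to replace $P_{ab}$ by the corresponding entry of
\[
\clip(\mP)=\mP(\mI+\mP^\top\mP/\tau^2)^{-1}.
\]
On the initial Gaussian state this changes almost nothing. But $\clip$ is bounded in operator norm, and it is a rational function. Hence a translation of low rank, however large, changes $\clip(\mP)$ by a bounded matrix of low rank. A random entry of such a matrix is small. The clipped phase thus nearly commutes with every query, and we can plant the $r$th link just before round $r$. The last link is then never needed.

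\subsection{Related Work}

\paragraph{Packing and covering.}
Besides \cite{DK26}, lower bounds are known for Dantzig--Wolfe-type methods \cite{KY15} and, conditionally, from the hardness of linear systems \cite{KWZ20}. Neither gives an unconditional bound for general matrix-vector algorithms.

\paragraph{Matrix games.}
For additive error, the deterministic complexity is $\widetilde\Theta(\eps^{-2/3})$ \cite{KS26,KOS26}. Wu and Fang \cite{WF26} prove the randomized lower bound $\Omega(\eps^{-2/3}/(\log^{7/3}(1/\eps)\log\log(1/\eps)))$ for finding an equilibrium. Theorem~\ref{thm:additive} improves the logarithmic factor, applies to the value alone, and covers quantum algorithms.

\paragraph{Parallel queries and planted signals.}
Revealing a hidden chain one step per round is the standard method for parallel lower bounds in convex optimization \cite{Nem94,BJLLS19,DG20}. Garg et al.\ \cite{GKNS21} extended it to quantum algorithms using the hybrid argument of \cite{BBBV97}. Those constructions hide information behind a nonlinear function, which is unavailable for a linear oracle. Hiding a signal from classical linear queries with Gaussian noise is also standard \cite{PW13,SAR18,KW23}, and Section~\ref{sec:classical} follows that method.

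\paragraph{Quantum matrix-vector queries.}
This model was studied in \cite{CHL21}, mainly over finite fields. Childs \cite{Chi26} and Augustino et al.\ \cite{ACF26} recently proved nearly linear lower bounds over the reals, for problems including the determinant. Their arguments track the total rank of the queries, and we use their determinant bound in Section~\ref{sec:additive}. Our main theorem needs a different argument, because it counts rounds and allows $n^{1-\delta}$ queries in each. Viewing a random oracle in the Fourier basis is an idea from Zhandry's recording technique \cite{Zha19}.

\subsection{Paper Organization}

Section~\ref{sec:prelims} defines the oracle models. Section~\ref{sec:hiding} proves that a planted path cannot be followed faster than one link per round. Section~\ref{sec:main} embeds the path in a nonnegative game and proves the main lower bound. Section~\ref{sec:additive} treats additive error, and Section~\ref{sec:conclusion} concludes.

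\section{Notation and Preliminaries}\label{sec:prelims}

We write $\inner{\mA,\mM}=\operatorname{tr}(\mA^\top\mM)$. The operator norm, Frobenius norm and largest absolute entry are $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$ and $\|\cdot\|_{\max}$. Logarithms are natural, and $\be_a$ is a standard basis vector. The \emph{width} of a positive matrix is the ratio of its largest entry to its smallest.

\begin{definition}[Randomized algorithm with $q$ queries per round]\label{def:rand}
In each round the algorithm requests at most $q$ products $\mA\bv$ or $\mA^\top\bv$, and at most $q^2$ further measurements $\inner{\mA,\mM}$. The requests are measurable functions of its random seed and earlier answers. All answers are exact.
\end{definition}

\begin{definition}[Quantum algorithm with $q$ queries per round]\label{def:quantum}
The state space is $\Kcal=L^2(\Omega)$ for a $\sigma$-finite measure space $\Omega$, and the initial state $\phi_0$ is a unit vector. Round $r$ is specified by a measurable map $\mM_r:\Omega\to\R^{n\times n}$ with $\rank\mM_r(\omega)\le q$, and by a unitary $U_r$ on $\Kcal$. The round multiplies the state by $e^{i\inner{\mA,\mM_r(\omega)}}$ and then applies $U_r$. The final state is measured.
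\end{definition}

The usual oracle $|\by,\bz\rangle\mapsto|\by,\bz+\mA\by\rangle$ becomes a phase of rank one after a Fourier transform in $\bz$. Definition~\ref{def:quantum} therefore includes $q$ parallel left or right products, along with their inverses and controlled versions.

We use two standard facts.

\begin{fact}\label{fact:lip}
$|\val(\mA)-\val(\mB)|\le\|\mA-\mB\|_{\max}$. Duplicating rows or columns does not change the value.
\end{fact}

\begin{fact}\label{fact:states}
A measurement accepts two unit vectors $\psi,\psi'$ with probabilities that differ by at most $\|\psi-\psi'\|$.
\end{fact}

\section{Hiding a Path from Linear Queries}\label{sec:hiding}

Fix integers $N,T\ge1$, a noise level $\sigma>0$, and a finite index set $\Tcal$. The unknown is a family $\mH=(\mH_\alpha)_{\alpha\in\Tcal}$ of $N\times N$ matrices, called tiles. The algorithm queries
\begin{equation}\label{eq:tiled}
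\mA(\mH)=\mA_0+\sum_{\alpha\in\Tcal}\Phi_\alpha(\mH_\alpha).
\end{equation}
The matrix $\mA_0$ is known. Each $\Phi_\alpha$ is a known map of the form $\mX\mapsto\mL\mX\mL'$ or $\mX\mapsto\mL\mX^\top\mL'$.

Let $s_0=1$, and let $s_1,\dots,s_T$ be independent and uniform in $[N]$. For each $t\in[T]$, let $\alpha_t\in\Tcal$ be a function of $s_0,\dots,s_{t-2}$ (a constant when $t=1$). Assume that $\alpha_1,\dots,\alpha_T$ are always distinct. For $j\le T$, define the pattern $\mu^{(j)}$ of the first $j$ links by
\[
\mu^{(j)}_{\alpha_t}=\be_{s_{t-1}}\be_{s_t}^\top\quad(t\le j),\qquad \mu^{(j)}_\alpha=0\ \text{ for all other }\alpha .
\]
Let $\Dcal_j$ be the law of $\mH=\mu^{(j)}+\sigma\mG$. Here $\mG$ has independent standard Gaussian entries and is independent of $s$.

\begin{theorem}\label{thm:hiding}
Let $q\le N$. Consider a randomized or quantum algorithm that makes $q$ queries per round to $\mA(\mH)$ for $R\le T-1$ rounds. Its acceptance probabilities under $\Dcal_T$ and $\Dcal_{T-1}$ differ by at most
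\[
\frac{6T^2}{\sigma}\Big(\frac qN\Big)^{1/3}.
\]
\end{theorem}

In both models, we compare the real execution with a reference execution in which link $r$ appears just before round $r$. The reference execution is the same for $j=T$ and $j=T-1$, because $R\le T-1$.

\subsection{Randomized Algorithms}\label{sec:classical}

Fix the random seed. A product with $\mA(\mH)$ is determined by one product with each tile. A linear measurement of $\mA(\mH)$ is determined by one linear measurement of each tile. We may thus give the algorithm, in each round, $m\le qN+q^2\le2qN$ measurements of its choice of \emph{every} tile.

Apply Gram--Schmidt within each tile and drop the dependent measurements. Then all matrices $\mX$ ever measured against a given tile are orthonormal. Under $\Dcal_j$, conditionally on $s$ and on the earlier rounds, the new answers are independent. The answer to $\mX$ on tile $\alpha$ has law $\mathcal N(\inner{\mX,\mu^{(j)}_\alpha},\sigma^2)$.

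In the reference execution, answer round $r$ with independent samples from $\mathcal N(\inner{\mX,\mu^{(r)}_\alpha},\sigma^2)$. Apply the chain rule for relative entropy to the joint law of $s$ and the transcript. For $j\in\{T-1,T\}$, it gives
\[
\mathrm{KL}(\text{reference}\,\|\,\text{real})=\frac1{2\sigma^2}\sum_{r=1}^R\ \sum_{t=r+1}^{j}\E_{\rm ref}\sum_{\mX}X_{s_{t-1},s_t}^2 ,
\]
where the innermost sum is over the matrices measured against tile $\alpha_t$ in round $r$.

In the reference execution, the requests of round $r$ depend on $s$ only through $s_0,\dots,s_{r-1}$. The tile $\alpha_t$ depends only on $s_0,\dots,s_{t-2}$. For $t\ge r+1$, the pair $(s_{t-1},s_t)$ is therefore uniform on $[N]^2$ and independent of both. Since $\|\mX\|_F=1$, each expectation is at most $m/N^2$. The relative entropy is thus at most $T^2m/(2\sigma^2N^2)$.

By Pinsker's inequality, each real execution is within total variation distance $T\sqrt m/(2\sigma N)$ of the reference. The two acceptance probabilities differ by at most $T\sigma^{-1}\sqrt{2q/N}$. This proves Theorem~\ref{thm:hiding} for randomized algorithms. \qed

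\subsection{The Clipping Map}

For $\tau>0$ and $\mP\in\R^{N\times N}$, define
\[
\clip(\mP):=\mP\,(\mI+\mP^\top\mP/\tau^2)^{-1}.
\]
This map keeps the singular vectors of $\mP$ and sends each singular value $x$ to $x/(1+x^2/\tau^2)$.

\begin{lemma}\label{lem:clip}
The clipping map has the following properties.
\begin{enumerate}
\item[(i)] For all $\mP$, and all $\mM$ of rank at most $q$, we have $\|\clip(\mP+\mM)-\clip(\mP)\|_F^2\le3q\tau^2$.
\item[(ii)] If $\mP$ has independent $\mathcal N(0,1/(4\sigma^2))$ entries, then for all $a,b\in[N]$,
\[
\E\big(P_{ab}-\clip(\mP)_{ab}\big)^2\le\Big(\frac{N}{2\sigma^3\tau^2}\Big)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $\mP'=\mP+\mM$, $\mX=\mI+\mP^\top\mP/\tau^2$ and $\mX'=\mI+\mP'^\top\mP'/\tau^2$. Then
\[
\clip(\mP')-\clip(\mP)=\mM\mX'^{-1}+\mP\,\mX'^{-1}(\mX-\mX')\mX^{-1}.
\]
The matrix $\tau^2(\mX'-\mX)=\mM^\top\mP'+\mP^\top\mM$ has rank at most $2q$. The left side above therefore has rank at most $3q$. Its operator norm is at most $\tau$, since $x/(1+x^2/\tau^2)\le\tau/2$ for all $x$. This gives (i).

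For (ii), the singular values of $\mP-\clip(\mP)$ are $x^3/(\tau^2+x^2)\le x^3/\tau^2$. Write $\mP=\mG/(2\sigma)$, with $\mG$ standard Gaussian. Then
\[
\E\|\mP-\clip(\mP)\|_F^2\le\frac{\E\operatorname{tr}\big((\mG^\top\mG)^3\big)}{64\sigma^6\tau^4}\le\frac{15N^4}{64\sigma^6\tau^4}.
\]
The last step is Wick's formula: there are $15$ pairings, and each leaves at most four free indices. The map $\clip$ commutes with permutations of rows and columns, so all $N^2$ entries contribute equally. This gives (ii).
\end{proof}

The bound in (i) does not depend on the norm of $\mM$. This is what allows us to handle queries of unlimited precision.

\subsection{Quantum Algorithms}

\paragraph{The input as a register.}
Fix $s$ and $j\in\{T-1,T\}$. Let $p$ be the density of $\mu^{(j)}+\sigma\mG$. Adjoin an \emph{input register} $L^2(\R^{\Tcal\times N\times N})$ in the state $\sqrt{p(\mH)}$. Run the algorithm with the query phase $e^{i\inner{\mA(\mH),\mM_r(\omega)}}$, now a function of both $\mH$ and $\omega$. Measuring $\Kcal$ at the end gives exactly the algorithm's acceptance probability, averaged over $\mG$.

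By \eqref{eq:tiled},
\[
\inner{\mA(\mH),\mM_r(\omega)}=\inner{\mA_0,\mM_r(\omega)}+\sum_\alpha\inner{\mH_\alpha,\mM_{r,\alpha}(\omega)},\qquad \rank\mM_{r,\alpha}(\omega)\le q ,
\]
where $\mM_{r,\alpha}$ is the image of $\mM_r$ under the adjoint of $\Phi_\alpha$. We absorb the known phase $e^{i\inner{\mA_0,\mM_r(\omega)}}$ into $U_r$.

Take the unitary Fourier transform of the input register, with kernel $e^{-i\inner{\mP,\mH}}$. States become functions of $\mP=(\mP_\alpha)_\alpha$ and $\omega$. The query of round $r$ becomes the translation
\[
(\Ocal_r\psi)(\mP,\omega)=\psi\big((\mP_\alpha-\mM_{r,\alpha}(\omega))_\alpha,\ \omega\big).
\]
Let $\chi_0$ be the initial joint state when no link is planted. Under $|\chi_0|^2$, the entries of $\mP$ are independent $\mathcal N(0,1/(4\sigma^2))$. A shift in $\mH$ is a phase in $\mP$. The real initial state and the real state after round $r$ are therefore
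\[
\psi_0=S_1\cdots S_j\,\chi_0,\qquad \psi_r=U_r\Ocal_r\psi_{r-1},
\]
where $S_t$ is multiplication by $\exp\big(-i(\mP_{\alpha_t})_{s_{t-1},s_t}\big)$.

\paragraph{The reference execution.}
Set $\tau=\sigma^{-1}N^{2/3}q^{-1/6}$ and $\kappa=\sigma^{-1}(q/N)^{1/3}$. Let $W_t$ be multiplication by
\[
\exp\big(-i\clip(\mP_{\alpha_t})_{s_{t-1},s_t}\big).
\]
Each $W_t$ is a unitary on the input register alone, so it commutes with every $U_r$. It depends only on $s_0,\dots,s_t$. Define
\[
\chi_r:=U_r\Ocal_rW_r\,\chi_{r-1}\quad(1\le r\le R),\qquad V_r:=W_{r+1}\cdots W_j .
\]
The state $\chi_r$ depends only on $s_0,\dots,s_r$, and it does not depend on $j$.

\begin{lemma}\label{lem:hybrid}
For $0\le r\le R$, we have $\E_s\|\psi_r-V_r\chi_r\|\le(\tfrac12+\sqrt3\,r)\,T\kappa$.
\end{lemma}

\begin{proof}
We use the inequality
\begin{equation}\label{eq:phases}
\Big|\prod_te^{i\theta_t}-\prod_te^{i\theta'_t}\Big|\le\sum_t|\theta_t-\theta'_t| ,
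\end{equation}
valid for real $\theta_t,\theta'_t$. For $r=0$, inequality \eqref{eq:phases} and Lemma~\ref{lem:clip}(ii) give, for every $s$,
\[
\|\psi_0-V_0\chi_0\|\le T\cdot\frac{N}{2\sigma^3\tau^2}=\frac{T\kappa}{2}.
\]

For $r\ge1$, we have $V_{r-1}=V_rW_r$, and $V_r$ commutes with $U_r$. Hence
\[
\psi_r-V_r\chi_r=U_r\Ocal_r\big(\psi_{r-1}-V_{r-1}\chi_{r-1}\big)+U_r\Ocal_r\big(V_r-\Ocal_r^{-1}V_r\Ocal_r\big)W_r\chi_{r-1}.
\]
The norm of the first term is the error from the previous round.

For the second term, note that $\Ocal_r^{-1}W_t\Ocal_r$ is again a multiplication operator. It is obtained from $W_t$ by replacing $\mP_{\alpha_t}$ with $\mP_{\alpha_t}+\mM_{r,\alpha_t}(\omega)$. Put
\[
\mD_\alpha(\mP,\omega):=\clip\big(\mP_\alpha+\mM_{r,\alpha}(\omega)\big)-\clip(\mP_\alpha).
\]
Since $W_r$ multiplies by a phase, $|W_r\chi_{r-1}|=|\chi_{r-1}|$ pointwise. By \eqref{eq:phases}, the second term has norm at most
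\begin{equation}\label{eq:step}
\sum_{t=r+1}^{j}\Big(\int\big(\mD_{\alpha_t}(\mP,\omega)_{s_{t-1},s_t}\big)^2\,|\chi_{r-1}(\mP,\omega)|^2\,d\mP\,d\omega\Big)^{1/2}.
\end{equation}

Fix $t\ge r+1$ and condition on $s_0,\dots,s_{t-2}$. This fixes both $\alpha_t$ and $\chi_{r-1}$, and it leaves $(s_{t-1},s_t)$ uniform on $[N]^2$. By Lemma~\ref{lem:clip}(i), the conditional mean of the integral in \eqref{eq:step} is at most $3q\tau^2/N^2=3\kappa^2$. By Jensen's inequality, \eqref{eq:step} has mean at most $\sqrt3\,T\kappa$. The lemma follows by induction on $r$.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:hiding}]
Section~\ref{sec:classical} covers randomized algorithms. For a quantum algorithm, $V_R$ acts only on the input register. The final measurement therefore accepts $V_R\chi_R$ and $\chi_R$ with the same probability, and this probability does not depend on $j$. By Fact~\ref{fact:states} and Lemma~\ref{lem:hybrid}, the acceptance probability under $\Dcal_j$ is within $3T^2\kappa$ of its average over $s$. This holds for both $j=T$ and $j=T-1$, so the two acceptance probabilities differ by at most $6T^2\kappa$.
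\end{proof}

\section{Nearly-Tight Lower Bound for Packing and Covering}\label{sec:main}

We prove the main theorem with an additional parameter $\rho$ that bounds the width. Any $\rho\ge1/\eps$ gives the bound stated in the introduction.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $\eps\in(0,1/8]$, $\rho\ge4$, $q\ge1$ and $n\ge3$ satisfy $n\ge Cq(\eps^{-1}\log n)^{13}$. Consider a randomized or quantum algorithm with $q$ queries per round. Suppose that on every positive $n\times n$ matrix of width at most $\rho$, it outputs a $(1+\eps)$-estimate with probability at least $2/3$. Then it uses at least
\[
c\,\min\Big\{\frac1\eps,\sqrt{\frac\rho\eps}\Big\}\cdot\frac{\log n}{\log(q\eps^{-1}\log n)}
\]
rounds.
\end{theorem}

\subsection{Hard Instance Family}\label{sec:family}

\paragraph{Parameters.}
With $C_0=15360^3$, set
\begin{gather*}
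K=\Big\lfloor\min\Big\{\frac1{8\eps},\sqrt{\frac{\rho}{32\eps}}\Big\}\Big\rfloor,\qquad
\eta=\max\Big\{\frac1K,\frac4\rho\Big\},\qquad
N=\big\lceil C_0\,q\,(K\log n)^{12}\big\rceil,\\
\ell=\Big\lfloor\frac{\log(n/K)}{\log N}\Big\rfloor,\qquad
T=2K\ell-1,\qquad
\sigma=\frac1{64\,\ell K^2\sqrt{\log n}} .
\end{gather*}
Then $K\ge1$, $\eta\le1$ and $1\le\eta K^2\le1/(8\eps)$. Taking $C\ge2C_0$ gives $n\ge KN$, and hence $1\le\ell\le\log n$.

We construct a matrix of order $KN^\ell\le n$. Duplicating rows and columns brings its order to $n$. This preserves the value, the width and the form \eqref{eq:tiled}.

\paragraph{Rows and columns.}
Index the rows, and likewise the columns, by pairs $(k,w)$ with $k\in[K]$ and $w\in[N]^\ell$. Let $\bb_k$ be the indicator vector of block $k$. For a string $p\in[N]^{d-1}$ with $d\in[\ell]$, let $\mE_{k,p}$ be the following $KN^\ell\times N$ matrix. Its $a$th column is the indicator of the indices $(k,w)$ for which $w$ begins with $p$ followed by $a$.

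\paragraph{The path.}
Take $s_0,\dots,s_T$ as in Section~\ref{sec:hiding}. Write each $t\in\{0,\dots,T\}$ uniquely as
\[
t=2\ell(k_t-1)+2(d_t-1)+(t\bmod2),\qquad k_t\in[K],\quad d_t\in[\ell],
\]
and define
\[
p_t:=(s_{t-2(d_t-1)},\dots,s_{t-4},s_{t-2})\in[N]^{d_t-1},\qquad \bz_t:=\mE_{k_t,p_t}\be_{s_t}.
\]
In each block, the symbols with even index spell one \emph{special column}, and those with odd index spell one \emph{special row}. For even $t$, the vector $\bz_t$ marks the columns of block $k_t$ that agree with the special column in their first $d_t$ symbols. For odd $t$, it marks the rows that agree with the special row in the same way.

\paragraph{Tiles.}
There is one tile $\alpha=(t,p,p')$ for each $t\in[T]$, $p\in[N]^{d_{t-1}-1}$ and $p'\in[N]^{d_t-1}$. Set
\[
\Phi_\alpha(\mX)=
\begin{cases}
\ \ \ \mE_{k_{t-1},p}\,\mX\,\mE_{k_t,p'}^\top, & t\text{ even},\\[2pt]
-\,\mE_{k_t,p'}\,\mX^\top\mE_{k_{t-1},p}^\top, & t\text{ odd},
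\end{cases}
\qquad
\mA_0=\eta\bone\bone^\top+\sum_{k\in[K]}\bb_k\bb_k^\top+\frac1K\bone\bz_0^\top .
\]
The matrix $\mA_0$ is known, because $s_0=1$. Let $\alpha_t=(t,p_{t-1},p_t)$. These tiles are distinct, and $\alpha_t$ depends only on $s_0,\dots,s_{t-2}$. Theorem~\ref{thm:hiding} therefore applies to $\mA(\mH)$.

Without noise, the matrix with $j$ links is
\begin{equation}\label{eq:B}
\mB_j:=\mA(\mu^{(j)})=\eta\bone\bone^\top+\sum_{k\in[K]}\bb_k\bb_k^\top+\frac1K\bone\bz_0^\top
-\sum_{\substack{t\le j\\ t\text{ odd}}}\bz_t\bz_{t-1}^\top+\sum_{\substack{2\le t\le j\\ t\text{ even}}}\bz_{t-1}\bz_t^\top .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

We check that the noiseless matrices are positive, that their values differ, and that the noise preserves both properties.

\begin{lemma}\label{lem:entries}
For $j\in\{T-1,T\}$, all entries of $\mB_j$ lie in $[\eta,3]$.
\end{lemma}

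\begin{proof}
The first and third terms of \eqref{eq:B} together contribute between $\eta$ and $2$ to each entry. We show that the remaining terms sum to a matrix of zeros and ones.

Consider an entry in a diagonal block. Let $a$ be the number of initial symbols in which its row agrees with the special row. Define $b$ in the same way for its column. The negative links contribute $-\min\{a,b\}$, and the positive links contribute $\min\{a,\max\{b-1,0\}\}$. The sum of these is $-1$ or $0$, and $\bb_k\bb_k^\top$ adds $1$. Deleting link $T$ affects only the entry with $a=b=\ell$ in block $K$, and changes it from $0$ to $1$.

An off-diagonal block $(k,k+1)$ contains only the positive link $t=2\ell k$. The other blocks contain no link.
\end{proof}

\begin{lemma}\label{lem:values}
Let $v=\eta+1/K$. Then $\val(\mB_T)\le v$ and $\val(\mB_{T-1})\ge v+1/K^2$.
\end{lemma}

\begin{proof}
Let $\bx$ be uniform on the $K$ special rows, and let $\by$ be uniform on the $K$ special columns. Then $\bx^\top\bb_k=\bb_k^\top\by=1/K$ for all $k$. Moreover, $\bx^\top\bz_t=1/K$ for odd $t$, and $\bz_t^\top\by=1/K$ for even $t$. Since $T$ is odd,
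\[
\bx^\top\mB_T=v\bone^\top+\frac1K\Big(\bz_0-(\bz_0+\bz_2+\dots+\bz_{T-1})+(\bz_2+\dots+\bz_{T-1})\Big)^\top=v\bone^\top .
\]
In $\mB_{T-1}$, the links pair up as $\bz_t(\bz_{t+1}-\bz_{t-1})^\top$ for odd $t\le T-2$. Each pair annihilates $\by$, so $\mB_{T-1}\by=(v+1/K^2)\bone$.
\end{proof}

\begin{lemma}\label{lem:noise}
Under $\Dcal_j$, with probability at least $0.99$, we have $\|\mA(\mH)-\mB_j\|_{\max}\le1/(8K^2)$.
\end{lemma}

\begin{proof}
The tiles have at most $TN^{2\ell}\le2n^3$ entries in total. By a union bound, all entries of $\mG$ are at most $4\sqrt{\log n}$ in absolute value, except with probability $4n^{-5}\le0.01$.

For each $t$, an entry of $\mA(\mH)$ involves at most one tile entry. Each block is touched by fewer than $2\ell$ values of $t$. The noise in any entry is thus at most $2\ell\sigma\cdot4\sqrt{\log n}=1/(8K^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
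On the event of Lemma~\ref{lem:noise}, the entries of $\mA(\mH)$ lie in $[7\eta/8,\,25/8]$. The matrix is then positive, with width at most $4/\eta\le\rho$. By Fact~\ref{fact:lip} and Lemma~\ref{lem:values}, its value is at most $v+1/(8K^2)$ under $\Dcal_T$, and at least $v+7/(8K^2)$ under $\Dcal_{T-1}$. Since $v\le2\eta$ and $1\le\eta K^2\le1/(8\eps)$, the ratio of these two thresholds is
\[
1+\frac6{8K^2v+1}\ \ge\ 1+\frac6{17\eta K^2}\ \ge\ 1+\frac{48}{17}\eps\ >\ (1+\eps)^2 .
\]
A $(1+\eps)$-estimate therefore determines $j$. Comparing the algorithm's output with a fixed threshold gives a test whose acceptance probabilities differ by at least $2\cdot\frac23\cdot0.99-1>0.3$.

If the algorithm used at most $T-1$ rounds, Theorem~\ref{thm:hiding} would bound this difference by
\[
\frac{6T^2}{\sigma}\Big(\frac qN\Big)^{1/3}\le1536\,K^4\ell^3\sqrt{\log n}\,\Big(\frac qN\Big)^{1/3}\le1536\,C_0^{-1/3}=0.1 .
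\]
So it uses at least $T\ge K\ell$ rounds.

Finally, $K\le N$ and $KN\le n$ give $K\le\sqrt n$, and hence $\ell\ge\log n/(4\log N)$. We also have $\log N=O(\log(q\eps^{-1}\log n))$ and $K=\Omega(\min\{1/\eps,\sqrt{\rho/\eps}\})$. The stated bound follows.
\end{proof}

\begin{remark}[Finite precision]
Theorem~\ref{thm:main} also covers the quantum oracle that XORs a rounded copy of $\mA\by$ into a finite register, with $\by$ ranging over a finite set. Two of our rounds simulate one round of this oracle. Add $\mA\by$ to a continuous register in a narrow Gaussian state, XOR the rounded content into the target, and subtract $\mA\by$. Under $\Dcal_j$, each coordinate of $\mA\by$ is either a known constant, which needs no query, or has a density. In the second case it almost surely avoids the rounding boundaries. The mean simulation error therefore tends to zero with the width of the Gaussian state.
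\end{remark}

\section{Zero-Sum Games with Additive Error}\label{sec:additive}

For bounded width, Theorem~\ref{thm:main} gives $\Omega(\eps^{-1/2})$ rounds. The total number of queries in this regime is larger. In this section, randomized algorithms make matrix-vector products only, without the extra measurements of Definition~\ref{def:rand}.

\begin{theorem}\label{thm:additive}
Let $\eps$ be sufficiently small. Consider a randomized or quantum algorithm that, with probability at least $2/3$, estimates to additive error $\eps$ the value of every game with entries in $[-1,1]$ and at most $\eps^{-2/3}$ rows and columns. It makes $\Omega(\eps^{-2/3}/\log^{1/3}(1/\eps))$ queries in total.
\end{theorem}

We reduce from the determinant of a random orthogonal matrix. The quantum part of the next fact is due to Augustino et al.\ \cite{ACF26}; see also \cite{Chi26}. We include the short proof.

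\begin{fact}\label{fact:det}
Let $\mQ$ be a Haar-random $m\times m$ orthogonal matrix. The output of a randomized or quantum algorithm that makes fewer than $m/2$ queries to $\mQ$ is independent of $\det\mQ$.
\end{fact}

\begin{proof}
Classical queries reveal the restriction of $\mQ$ to a proper subspace. On the complement $\mQ$ is still Haar distributed, so its determinant is a uniform sign.

Now consider a quantum algorithm with $r<m/2$ queries. As a function of $\mQ$, its final state is an $L^2$ limit of finite sums $\sum_\mM e^{i\inner{\mQ,\mM}}\phi_\mM$ with $\rank\mM\le r$. This follows by induction, approximating each query map pointwise by finitely valued maps. An acceptance probability is therefore an $L^1$ limit of combinations of functions $e^{i\inner{\mQ,\mM}}$ with $\rank\mM\le2r<m$.

For such an $\mM$, choose a reflection $\mJ$ with $\mJ\mM=\mM$. The map $\mQ\mapsto\mJ\mQ$ preserves Haar measure and $\inner{\mQ,\mM}$, and it negates the determinant. Hence $\E[e^{i\inner{\mQ,\mM}}\det\mQ]=0$.
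\end{proof}

\begin{lemma}\label{lem:parity}
There are absolute constants $a\in(0,1)$ and $b>0$ such that the following hold for odd $m\ge3$.
\begin{enumerate}
\item[(i)] Given $\det\mQ=1$, with probability at least $0.99$ there is a unit vector $\bv$ with $\mQ\bv=\bv$ and $\bone^\top\bv\ge a$.
\item[(ii)] Given $\det\mQ=-1$, with probability at least $0.99$ we have $\|(\mI-\mQ^\top)^{-1}\bone\|_2\le bm$.
\end{enumerate}
\end{lemma}

\begin{proof}
A rotation in odd dimension has eigenvalue $1$. By invariance under conjugation, the corresponding eigenvector is uniform on the sphere, up to sign. This gives (i).

In case (ii), the eigenvalues are $-1$ and $e^{\pm i\theta_j}$ for $j\le(m-1)/2$, where $\theta_j\in(0,\pi)$. By the determinantal form of the Weyl integration formula \cite[Chapter 3]{Mec19}, the expected density of these angles is
\[
\frac2\pi\sum_{j=0}^{(m-3)/2}\cos^2\big((j+\tfrac12)\theta\big)\le\frac m\pi .
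\]
So all angles exceed $\delta/m$, except with probability $\delta/\pi$. The sum of $\theta_j^{-2}$ over the angles exceeding $\delta/m$ has mean at most $m^2/(\pi\delta)$. Take $\delta$ to be a small constant and use $|1-e^{i\theta}|\ge2\theta/\pi$. Markov's inequality gives $\|(\mI-\mQ)^{-1}\|_F^2=O(m^2)$ with probability at least $0.995$.

Given the spectrum, invariance under conjugation shows that $\|(\mI-\mQ^\top)^{-1}\bone\|_2^2$ has mean $\|(\mI-\mQ)^{-1}\|_F^2$. A second use of Markov's inequality gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Let $m$ be odd and large. Let $\mF$ be a fixed orthogonal matrix with $\|\mF\|_{\max}\le\sqrt{2/m}$, such as the discrete Hartley transform. Put
\[
\mD=\beta\,\mF(\mI-\mQ),\qquad \beta=c_1\sqrt{m/\log m}.
\]
Given either determinant, each column of $\mF\mQ$ is uniform on the sphere. For a small absolute constant $c_1$, a union bound gives $\|\mD\|_{\max}\le1$ with probability at least $0.99$.

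Consider
\[
f(\mQ)=\min_{\|\bw\|_1\le1}\ \max\Big\{\|\mD\bw\|_\infty,\ \frac12\Big(\frac a{\sqrt m}-\bone^\top\bw\Big)\Big\}.
\]
This is the value of a $2m\times(2m+1)$ game. Its rows are the vertices $\pm\be_i$ of the $\ell_1$ ball. Its columns are the $2m$ signed coordinates of $\mD\bw$, together with the last affine function. Its entries lie in $[-1,1]$ when $\|\mD\|_{\max}\le1$. The game matrix is a known matrix plus $\mL\mQ^\top\mL'$ for known $\mL$ and $\mL'$. Each query to it can thus be answered with one query to $\mQ$.

On the event in Lemma~\ref{lem:parity}(i), the point $\bw=\bv/\sqrt m$ is feasible and shows that $f(\mQ)=0$. On the event in Lemma~\ref{lem:parity}(ii), every $\bw$ satisfies
\[
\bone^\top\bw\le bm\,\|(\mI-\mQ)\bw\|_2\le\frac{b\,m^{3/2}}{\beta}\,\|\mD\bw\|_\infty .
\]
Splitting on whether $\bone^\top\bw\le a/(2\sqrt m)$, we obtain
\[
f(\mQ)\ge\min\Big\{\frac a{4\sqrt m},\ \frac{a\beta}{2bm^2}\Big\}\ge\frac{c_2}{m^{3/2}\sqrt{\log m}}
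\]
for an absolute constant $c_2>0$.

Choose the largest odd $m$ for which this bound exceeds $2\eps$. Then $m=\Theta(\eps^{-2/3}/\log^{1/3}(1/\eps))$, and $2m+1\le\eps^{-2/3}$ for small $\eps$. The algorithm determines $\det\mQ$ with probability at least $\frac23\cdot0.98>\frac12$. By Fact~\ref{fact:det}, it makes at least $m/2$ queries.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The $1/\eps$ rate for packing and covering LPs cannot be improved in the matrix-vector model by randomization, by quantum superposition, or by $n^{1-\delta}$ simultaneous queries. The quantum proof rests on Theorem~\ref{thm:hiding}, which does not refer to linear programming. It applies to any problem into which a planted path can be embedded with weak Gaussian noise. Two questions remain open here: the exact logarithmic factors for randomized and quantum algorithms, and their total query complexity for widths between $1$ and $1/\eps$.

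\begin{thebibliography}{MRWZ16}
\small
\bibitem[ACF+26]{ACF26} B.~Augustino, S.~Chakrabarti, E.~Fontana, D.~Herman, J.~L.~Kim, G.~Ozgul, and N.~Voronova. Near-optimal quantum lower bounds for convex optimization via Fourier rank. arXiv:2609.09035, 2026.
\bibitem[AO15]{AO15} Z.~Allen-Zhu and L.~Orecchia. Using optimization to break the epsilon barrier: A faster and simpler width-independent algorithm for solving positive linear programs in parallel. In \emph{SODA}, 2015.
\bibitem[BBBV97]{BBBV97} C.~H.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.}, 1997.
\bibitem[BJL+19]{BJLLS19} S.~Bubeck, Q.~Jiang, Y.~T.~Lee, Y.~Li, and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. In \emph{NeurIPS}, 2019.
\bibitem[Chi26]{Chi26} A.~M.~Childs. Quantum lower bounds for convex optimization and real matrix-vector query problems. arXiv:2609.05679, 2026.
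\bibitem[CHL21]{CHL21} A.~M.~Childs, S.-H.~Hung, and T.~Li. Quantum query complexity with matrix-vector products. In \emph{ICALP}, 2021.
\bibitem[DG20]{DG20} J.~Diakonikolas and C.~Guzm\'an. Lower bounds for parallel and randomized convex optimization. \emph{J. Mach. Learn. Res.}, 2020.
\bibitem[DK26]{DK26} J.~Diakonikolas and G.~Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
\bibitem[GKNS21]{GKNS21} A.~Garg, R.~Kothari, P.~Netrapalli, and S.~Sherif. No quantum speedup over gradient descent for non-smooth convex optimization. In \emph{ITCS}, 2021.
\bibitem[KOS26]{KOS26} I.~Karmarkar, L.~O'Carroll, and A.~Sidford. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347, 2026.
\bibitem[KS26]{KS26} G.~Kornowski and O.~Shamir. The oracle complexity of simplex-based matrix games. arXiv:2412.06990.
\bibitem[KW23]{KW23} P.~Kacham and D.~P.~Woodruff. Lower bounds on adaptive sensing for matrix recovery. arXiv:2311.17281, 2023.
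\bibitem[KWZ20]{KWZ20} R.~Kyng, D.~Wang, and P.~Zhang. Packing LPs are hard to solve accurately, assuming linear equations are hard. In \emph{SODA}, 2020.
\bibitem[KY15]{KY15} P.~Klein and N.~E.~Young. On the number of iterations for Dantzig--Wolfe optimization and packing-covering approximation algorithms. \emph{SIAM J. Comput.}, 2015.
\bibitem[LN93]{LN93} M.~Luby and N.~Nisan. A parallel approximation algorithm for positive linear programming. In \emph{STOC}, 1993.
\bibitem[Mec19]{Mec19} E.~S.~Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.
\bibitem[MRWZ16]{MRWZ16} M.~W.~Mahoney, S.~Rao, D.~Wang, and P.~Zhang. Approximating the solution to mixed packing and covering LPs in parallel $\widetilde O(\eps^{-3})$ time. In \emph{ICALP}, 2016.
\bibitem[Nem94]{Nem94} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{J. Complexity}, 1994.
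\bibitem[PW13]{PW13} E.~Price and D.~P.~Woodruff. Lower bounds for adaptive sparse recovery. In \emph{SODA}, 2013.
\bibitem[SAR18]{SAR18} M.~Simchowitz, A.~El~Alaoui, and B.~Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. In \emph{STOC}, 2018.
\bibitem[WF26]{WF26} W.~Wu and C.~Fang. Randomized matvec lower bounds for simplex-based matrix games. arXiv:2610.02095, 2026.
\bibitem[You01]{You01} N.~E.~Young. Sequential and parallel algorithms for mixed packing and covering. In \emph{FOCS}, 2001.
\bibitem[Zha19]{Zha19} M.~Zhandry. How to record quantum queries, and applications to quantum indifferentiability. In \emph{CRYPTO}, 2019.
\end{thebibliography}

\end{document}
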